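\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\GG}{{\mathbb G}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\be}{{\mathbf e}}
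\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\das}{\dashrightarrow}

\begin{document}

\title[Optimal bounds for semistable reduction]{Flagged canonical models and optimal bounds for semistable reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
We work over $\CC$. The letter $C$ denotes a positive constant, not always the same, which depends only on the dimensions of the varieties involved.

\subsection{Prologue: the size of the base change}
By \cite{Ab}, Theorem 1.1.1, a family of projective varieties acquires a flat model with semi-log-canonical fibers after an alteration of its base. We determine how large the alteration has to be, and we obtain a semistable model.

A morphism of smooth projective varieties is \emph{semistable} if, in local coordinates adapted to a simple normal crossings (snc) divisor on the base and to its snc preimage, it is given by $t_j=\prod_{i\in I_j}z_i$ with disjoint nonempty sets $I_j$. Such a morphism has all the properties asked for in \cite{Ab}, with no boundary divisor.

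\begin{theorem}\label{Th:main}
Let $X\to B$ be a morphism of projective varieties, with $\dim B=b\geq1$. Assume that the generic fiber $X_\eta$ is geometrically integral of dimension $n\geq 1$, and has degree $d\geq2$ for some very ample line bundle on $X$. There exist an alteration $B_1\to B$ and a modification $Y$ of the main component of $X\times_BB_1$ with the following properties, where $C=C(n,b)$:
\begin{enumerate}
\item $Y\to B_1$ is semistable;
\item $\deg(B_1/B)\leq\exp(C\,d^{\,n+1})$;
\item if $X_\eta$ is smooth, the modification is an isomorphism on generic fibers.
\end{enumerate}
If $B$ is a smooth curve and $0\in B$ is given, one can also arrange that the ramification indices of $B_1$ over $0$ are at most $\exp\big(C\sqrt{d^{\,n+1}\log d}\,\big)$.
\end{theorem}

Both bounds are optimal up to the value of $C$, even for the weaker conclusion of \cite{Ab}. By a \emph{locally stable model} over $B_1$ we mean a flat projective family of pairs $(Y,D)\to B_1$ with semi-log-canonical fibers and $K_{Y/B_1}+D$ $\QQ$-Cartier, where $Y$ is birational over $B_1$ to the main component of $X\times_BB_1$.

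\begin{theorem}\label{Th:lower}
For each $n\geq 1$ there is $c>0$ with the following property. For all $b\geq1$ and all large $d$ there is a morphism $X\to B$ as above, with $X_\eta$ a smooth hypersurface, such that every alteration over which a locally stable model exists has degree at least $\exp(c\,d^{\,n+1})$. When $b=1$, all ramification indices of such an alteration over a certain point are at least $\exp\big(c\sqrt{d^{\,n+1}\log d}\,\big)$.
\end{theorem}

\subsection{Earlier work}
Semistable reduction over a curve is proved in \cite{KKMS}. Over any base, Abramovich and Karu \cite{AK} obtained flat toroidal families with reduced fibers. The construction of \cite{Ab}, which follows de Jong \cite{dJ}, gives worse singularities, but it is canonical once a tower of fibrations by curves is chosen. Adiprasito, Liu and Temkin \cite{ALT} proved semistable reduction over any base. Abramovich, Temkin and W\l odarczyk \cite{ATW} showed that a smooth generic fiber can be kept. Thus (1) and (3) of Theorem \ref{Th:main} are known, and the estimates are what is new.

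For families of curves the base change is governed by monodromy \cite{DM,Xi}. We know of no earlier estimate for semistable reduction in arbitrary relative dimension, and the existing proofs do not come close to (2). The known bounds for Hironaka's algorithm climb the Grzegorczyk hierarchy with the dimension \cite{BGMW}. In a tower of curves, each discriminant squares the degree. The bound of \cite{HPPS} for the combinatorial step of \cite{KKMS} is doubly exponential in the volume of the polytopes.

Our theorem has two limitations. We do not compute $C$. Also, the final model is not functorial, and we make no claim about smooth fibers other than the generic one.

\subsection{Discarding the discriminants}
As in \cite{Ab} we add a plurifibration to the data. We ask less of it: the \emph{foliations} it defines should be logarithmically regular, while the fibrations themselves may remain rational maps. The discriminants then need not lie in the boundary. It turns out that the ample model of a generic combination of the canonical classes of these foliations is automatically a toroidal orbifold, and that its size is controlled by a single volume.

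Combinations of $K_X$ with the canonical class of one foliation are studied in \cite{SS,CHL}. The comparison between the relative and the foliated minimal model programs comes from \cite{ACSS}. Bounding the components of a fiber through lower bounds for their volumes is familiar from stable pairs \cite{HMX}.

\subsection{The setup}
A \emph{datum} consists of
\begin{enumerate}
\item a morphism $f:P\to B$ of projective varieties, with $P$ normal, $\dim B=b\geq 1$, and $P_\eta$ geometrically integral of dimension $r\geq1$;
\item a base point free divisor $H$ on $P$, ample over $B$;
\item an effective Cartier divisor $Z$ on $P$, and an \'etale $B$-morphism $(x_1,\dots,x_r):U=P\smallsetminus Z\to\GG_m^r\times B$.
\end{enumerate}
Let $K_i$ be the algebraic closure of $\CC(B)(x_{i+1},\dots,x_r)$ in $K_0=\CC(P)$. These fields form a rational plurifibration in the sense of \cite{Ab}. Put
$$\partial_i=x_i\,\partial/\partial x_i,\qquad \theta_i=\partial_1\wedge\dots\wedge\partial_i .$$
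To \emph{modify the base} is to replace $B$ by a smooth projective modification with an snc divisor $\Delta$, to replace $P$ by the normalized main component of its pullback, and to add $f^*\Delta$ to $Z$. We write $f$ for every structure map to $B$, and we often omit pullbacks from the notation.

A \emph{model} is a normal projective variety $W$ with a birational morphism $\mu:W\to P$. Let $D$ be the reduced preimage of $Z$. Let $\cF_i\subset T_W(-\log D)$ be the saturated subsheaf generically spanned by $\partial_1,\dots,\partial_i$; it is the annihilator of $K_i$. Let $F_i$ be minus the divisor of $\theta_i$ as a rational section of $\det\cF_i$, so that
$$\det\cF_i=\cO(-F_i),\qquad F_0=0.$$
The divisor $F_i$ is effective, since $\theta_i$ pairs to $1$ with $d\log x_1\wedge\dots\wedge d\log x_i$. It is compatible with birational contractions between models. If all $F_i$ are $\QQ$-Cartier we set, as in \cite{AH},
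$$\cW=\Big[\Spec_W\bigoplus_{a\in\ZZ^r}\cO\big(\textstyle\sum a_iF_i\big)\,\Big/\,\GG_m^r\Big].$$
This is a Deligne--Mumford stack with coarse space $W$. Its charts are the simultaneous index one covers of the $F_i$, and its stabilizers act faithfully on $\bigoplus\cO(F_i)$.

Consider any toroidal Deligne--Mumford stack $(\cW,D)$ whose open stratum is a scheme \'etale over $\GG_m^r\times B$. We call it \emph{flagged} if it is log smooth over $(B,\Delta)$ and each $\cF_i$ is a subbundle of $T_\cW(-\log D)$. This property and the divisors $F_i$ are preserved by toroidal modifications, stacky ones included, and by saturated base change to another snc pair. The Cartier divisors
$$R_i=F_i-F_{i-1}+\dv x_i$$
are supported on $D$. They define a map $\rho=(\rho_1,\dots,\rho_r)$ from the cone complex of $\cW$ to $\RR^r$, which is linear on each cone $\sigma$ and integral on its lattice $N_\sigma$.

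\subsection{Main results: twisted version}
Fix once and for all a transcendental number $\tau>2$.

\begin{theorem}\label{Th:model}
After a suitable modification of the base, a datum has a unique model $W$ such that
\begin{enumerate}
\item the $F_i$ are $\QQ$-Cartier and $\sum_{i=1}^r\tau^{r-i}F_i$ is ample over $P$, and
\item $\cW$ is flagged.
\end{enumerate}
Each component of $D$ maps onto $B$ or onto a component of $\Delta$. The map $\cW\to P$ is an isomorphism over every open subset of $P$ on which all $F_i$ are zero. One can take $\Delta$ to be a nonempty sum of $b$ smooth divisors, containing the preimage of any given proper closed subset of the original base.
\end{theorem}

\begin{theorem}\label{Th:size}
Assume that on $P_\eta$ each $x_i$ is a ratio of two sections of $H$, and each $H-F_i$ is linearly equivalent to an effective divisor. Put $V=H^r\cdot P_\eta$. Then $\cW$ has the following properties.
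\begin{enumerate}
\item For each component $\Delta'$ of $\Delta$, the sum of the coefficients of $f^*\Delta'$ is at most $CV$.
\item Let $\sigma$ be a horizontal ray, or a two-dimensional cone whose rays map onto the same ray of the base. There is a nonzero $v\in N_\sigma$ with $f(v)=0$ and $|\rho(v)|\leq CV$.
\end{enumerate}
\end{theorem}

\subsection{Main results: removing the twisting}
An \emph{orbifold family} is a morphism $f:\cY\to B$ with geometrically integral generic fiber, such that
\begin{enumerate}
\item $B$ is a smooth projective variety with an snc divisor $\Delta$;
\item $\cY$ is a smooth connected Deligne--Mumford stack with projective coarse space $Y$, whose stabilizers are trivial in codimension one and act faithfully on some direct sum of line bundles;
\item $f^{-1}(\Delta)$ is snc, and $f$ is log smooth for these divisors.
\end{enumerate}
We call the family semistable if $f^*\Delta$ is reduced.

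\begin{theorem}\label{Th:untwist}
Let $\cY\to B$ be a semistable orbifold family whose stabilizers have order at most $M$. There are an alteration $B_1\to B$ of degree at most $M^C$ and a modification of the main component of $Y\times_BB_1$ which is a smooth projective variety, semistable over $B_1$. If the generic fiber of $\cY$ is a scheme, it is not modified.
\end{theorem}

\section{Proofs}

\subsection{Proof of Theorem \ref{Th:model}}\label{Sec:model}
Besides \cite{BCHM} and the negativity lemma (\cite{KM}, Lemma 3.39), we use three results.

\begin{itemize}
\item[\bf A.] (\cite{AK}, Theorem 2.1 and Proposition 4.4.) After projective modifications of source and target, a morphism of projective varieties with geometrically integral generic fiber becomes an equidimensional toroidal morphism of strict toroidal embeddings, with smooth target. The source is a toroidal modification of an snc pair, and its boundary contains the preimage of any given proper closed subset.
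\item[\bf B.] (\cite{ACSS}, Theorem 3.9; see also \cite{CHLX}.) Let $(\cF,\Gamma)$ be a log canonical algebraically integrable foliated pair on a normal projective variety $W$. Then $\overline{NE}(W)$ is generated by its $(K_\cF+\Gamma)$-nonnegative part and by curves tangent to $\cF$ on which $K_\cF+\Gamma$ has degree at least $-2\dim W$. If $\cF$ is induced by a morphism, the morphism contracts these curves.
\item[\bf C.] (\cite{Be}, Theorem 1.4.) A log canonical pair $(W,D)$ with $D$ reduced and $T_W(-\log D)$ locally free is toroidal.
\end{itemize}

{\sc Logarithmic orders.} Let $E$ be a divisorial valuation of $K_0$. For a rational form or polyvector field $\alpha$, we write $\ord_E\alpha$ for its order along $E$ as a section of $\bigwedge\Omega^1(\log E)$ or $\bigwedge T(-\log E)$. A finite extension multiplies these orders by the ramification index. The log discrepancy $A_{W,\Gamma}(E)$ is $1/k$ times the order of a local generator of $k(K_W+\Gamma)$. We use two facts about a subfield $\CC\subset K'\subset K_0$ of transcendence degree $p$.
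\begin{itemize}
\item[(L1)] A logarithmic form on a toroidal model of $K'$, regular at the center of $E$, has nonnegative order.
\item[(L2)] There are $g_1,\dots,g_p\in K'$ with $\ord_E(d\log g_1\wedge\dots\wedge d\log g_p)=0$.
\end{itemize}
For (L2), note that $E|_{K'}$ is trivial or divisorial. Take lifts of a transcendence basis of its residue field, together with a uniformizer in the second case.

On a model where $F_i$ is $\QQ$-Cartier, put
$$\beta_i(E)=-\ord_E\theta_i-\ord_EF_i .$$
This is minus the order of a local generator of $\det\cF_i$. The divisor $F_i$ is the log canonical divisor of the foliation $\cF_i$ with boundary the non-invariant part of $D$. That foliated pair is log canonical exactly when $\beta_i\geq0$.

{\sc Uniqueness.} Let $W$ satisfy (1), and put $F=\sum\tau^{r-i}F_i$. Over an open subset of $P$ on which all $F_i$ are zero, $F$ is effective, exceptional and relatively ample. It is therefore zero, and $\cW\to P$ is an isomorphism there. This applies to $U$.

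If $W$ also satisfies (2), a local generator of $\det\cF_i$ pairs to $1$ with a regular logarithmic form, so $\beta_i\geq0$ by (L1). Let $W'$ be a second such model, with divisor $F'$. The inequalities $\beta_i\geq 0$ say that the pullback of $F$ to a common resolution pushes forward to a divisor $\leq F'$ on $W'$. By the negativity lemma, $F\leq F'$ on the resolution. By symmetry they are equal, and ampleness gives $W=W'$. This argument does not use projectivity of the base.

{\sc A toroidal tower.} We construct projective toroidal models $(X_i,\Delta_i)$ of the fields $K_i$ and equidimensional toroidal morphisms $X_0\to\dots\to X_r$. Start with a log resolution $X_0$ of $(P,Z)$. Include in $\Delta_0$ the preimage of a nonzero effective divisor on $B$ containing the given closed subset. Given $X_0\to\dots\to X_i$, apply {\bf A} to the graph of a rational map from $X_i$ to a model of $K_{i+1}$, and to the preimage of $\Delta_i$. Then replace $X_0,\dots,X_{i-1}$ by their saturated pullbacks, which preserves log smoothness and equidimensionality. At the last step use the model $B$ of $K_r$.

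Pull the tower back to the barycentric subdivision of $X_r$, so that $\Delta_r$ is a sum of $b$ smooth divisors. We modify the base to $(B,\Delta)=(X_r,\Delta_r)$. Finally, make $X_0$ simplicial by a projective subdivision without new rays. Now $X_0$ is a $\QQ$-factorial klt model. Each of its prime divisors maps onto $X_i$ or onto a divisor of $X_i$, and each $\Delta_i$ is the support of an effective Cartier divisor.

Let $W$ be a model which is a birational contraction of $X_0$ and has a morphism $\pi_i:W\to X_i$. Let $\Gamma_i$ be the reduced divisor $D\cup\pi_i^{-1}(\Delta_i)$, and let $\omega_i$ generate $K_{X_i}+\Delta_i$ at the center of $E$. We claim that
\begin{equation}\label{Eq:beta}
\begin{gathered}
F_i\sim K_W+\Gamma_i-\pi_i^*(K_{X_i}+\Delta_i),\\
\beta_i(E)=A_{W,\Gamma_i}(E)-\ord_E\omega_i,
\end{gathered}
\end{equation}
the second formula holding when $F_i$ is $\QQ$-Cartier. Indeed, the sequence
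$$0\to\cF_i\to T_W(-\log\Gamma_i)\to\pi_i^*T_{X_i}(-\log\Delta_i)\to0$$
is exact in codimension one. This can be checked on $X_0$, where surjectivity follows from log smoothness. A component of $\Gamma_i-D$ maps onto a divisor, so all vector fields killing $K_i$ are tangent to it, and the kernel is $\cF_i$. Hence the top form $\Omega$ with $\theta_i\lrcorner\,\Omega=\omega_i$ has divisor $F_i$ as a section of $K_W+\Gamma_i$. Since $\ord_E\theta_i+\ord_E\Omega=\ord_E\omega_i$, we get \eqref{Eq:beta}.

Suppose that $W$ is $\QQ$-factorial and maps to $X_{i-1}$. We have $\Gamma_i\leq\Gamma_{i-1}$. Also $\omega_{i-1}$ is the wedge product of $\omega_i$ with a regular logarithmic form on $X_{i-1}$. So \eqref{Eq:beta} and (L1) give
\begin{equation}\label{Eq:monotone}
\beta_i\geq\beta_{i-1}\quad\text{on }W.
\end{equation}

{\sc Contracting the tower.} Take $H$ general in its linear system. Put $h=2\dim P+1$, and define on every model
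$$\Lambda_0=0,\qquad \Lambda_i=F_i+hH+\tau\Lambda_{i-1}.$$

\begin{lemma}\label{Lem:MMP}
There are birational contractions $X_0=W_0\das\dots\das W_r$ of $\QQ$-factorial klt models with the following properties for $i\geq1$. Here $M_i$ is the pullback of $\Lambda_i$ from $W_i$ to a common resolution.
\begin{enumerate}
\item $W_i$ maps to $X_i$, and $\beta_i\geq0$ on $W_i$.
\item $\Lambda_i-H$ is nef over $B$ on $W_i$.
\item $\ord_EM_i\leq-\ord_E\theta_i+\ord_E(hH+\tau M_{i-1})$ for all $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $W_{i-1}$ is constructed. We have $\beta_i\geq0$ on it, by \eqref{Eq:monotone} and $\beta_0=0$. Thus $(W_{i-1},\Gamma_i)$ is log canonical, by \eqref{Eq:beta} and (L1). The divisor $\Gamma_i$ is the support of an effective Cartier divisor $G$ pulled back from $P\times X_i$, and $(W_{i-1},\Gamma_i-\epsilon G)$ is klt for small $\epsilon>0$. The divisor $K'=F_i+(h-1)H$ is equivalent over $P\times X_i$ to the log canonical divisor of this pair. Since $W_{i-1}$ is birational to its image in $P\times X_i$, all divisors are relatively big.

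Let $A=\tau\Lambda_{i-1}+\delta A_0$, with $A_0$ ample and $\delta>0$. Run the $K'$-minimal model program over $P\times X_i$ with scaling of $A$, until $K'+A$ is relatively nef. It terminates by \cite{BCHM}, Corollary 1.4.2. The log discrepancies for $\Gamma_i$ do not decrease, so $\beta_i\geq0$ at each stage.

We may therefore apply {\bf B} at each stage. A curve contracted in $X_i$ but not in $P$ has $H$-degree at least $1$. Hence the cone of curves over $B$ is generated by its $K'$-nonnegative part and by curves contracted in $P\times X_i$. Consequently, if $K'+\lambda A$ is nef over $B$, and $K'+\lambda'A$ is nef over $P\times X_i$ for some $0\leq\lambda'\leq\lambda$, then $K'+\lambda'A$ is nef over $B$. At the start, $K'+\lambda A$ is ample over $B$ for large $\lambda$. Each step is trivial for the current divisor $K'+\lambda A$, so it preserves nefness over $B$. Thus $K'+A$ is nef over $B$ at the end.

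By finiteness of models (\cite{BCHM}, Theorem E), one output $W_i$ occurs for a sequence $\delta\to0$. In the limit we obtain (2), and we find that $M_i$ is at most the pullback of $\Lambda_i$ from $W_{i-1}$. Together with $\beta_i\geq0$ on $W_{i-1}$, this gives (3).
\end{proof}

{\sc The ample model.} On $W_r$ the divisor $\Lambda_r$ is equivalent over $P$ to the log canonical divisor of a klt pair. By the base point free theorem it has an ample model $W$ over $P$, and $W$ is klt for some boundary. Since the powers of $\tau$ are linearly independent over $\QQ$, \emph{each $F_i$ is $\QQ$-Cartier on $W$}. So $W$ satisfies (1), and it is isomorphic to $P$ over $U$. By Lemma \ref{Lem:MMP}(2), $\Lambda_r$ is ample over $B$.

From now on $\Lambda_i$ and $\beta_i$ refer to $W$. Put $\gamma_i(E)=\ord_E(\Lambda_i-M_i)$. Then $\gamma_i\geq0$ by the negativity lemma, and $\gamma_0=\gamma_r=0$. Lemma \ref{Lem:MMP}(3) reads
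\begin{equation}\label{Eq:gamma}
\tau\gamma_{i-1}\leq\gamma_i+\beta_i .
\end{equation}
The case $i=r$ gives $\beta_r\geq0$, so $(W,D)$ is log canonical by \eqref{Eq:beta}. Summing \eqref{Eq:gamma} gives
\begin{equation}\label{Eq:key}
\sum_{i=1}^r\tau^{r-i}\beta_i(E)\geq0\quad\text{for all }E .
\end{equation}
This inequality also holds on any normal variety which is quasi-finite and \'etale in codimension one over $W$.

\begin{lemma}\label{Lem:codim2}
Let $(\cO,\fm)$ be a regular two-dimensional local ring of such a variety. Then each $\cF_i$ is a direct summand of $\cT=T(-\log D)$ over $\cO$.
\end{lemma}

\begin{proof}
We may assume that the point lies on $D$. As the pair is log canonical, after an \'etale localization $D$ has one smooth branch or two transversal branches. The $\cF_i$ are reflexive, hence free. Suppose that $j$ is the first index for which $\cF_j$ is not a direct summand. Then $\cF_j=\cF_{j-1}\oplus\cO\xi$ with $\xi\in\fm\cT$.

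If there are two branches, let $E$ be the exceptional divisor of the blowup of $\fm$. A basis of $\cT$ is a logarithmic basis along $E$. So $\beta_i(E)\leq0$ for all $i$ and $\beta_j(E)<0$, contradicting \eqref{Eq:key}.

Thus $D=\{s=0\}$ and $\fm=(s,u)$. Complete $s,u$ to \'etale coordinates by functions $z_k$. The coefficients of a generator of $\det\cF_j$ generate an $\fm$-primary ideal. Lie derivatives along $\cF_j$ preserve $\cT$ and $\cF_j$, so $\cF_j$ preserves this ideal, and therefore preserves its radical $\fm$.

Let $E$ be the monomial valuation with $\ord_Es=2$ and $\ord_Eu=1$. The module $\cT$ has the basis $s\partial_s,\partial_u,\partial_{z_k}$, and $s\partial_s,u\partial_u,\partial_{z_k}$ is a logarithmic basis along $E$. Hence $\beta_i(E)\leq1$ for all $i$. Since $\cF_j$ preserves $\fm$, we have $\beta_i(E)\leq0$ for $i\leq j$. If $\xi(u)\in(s,u^2)$, then $\ord_E\xi\geq1$ and $\beta_j(E)\leq-1$. This contradicts \eqref{Eq:key}, because $\tau^{r-j}>\sum_{i>j}\tau^{r-i}$.

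After multiplying $\xi$ by a unit we therefore have $\xi(u)=\lambda u+cs^k$, with $\lambda\equiv1 \bmod\fm$ and $k\geq 1$. As $\xi(cs^k)\in\fm s^k$, replacing $u$ by $u+cs^k$ gives an equation of the same form with $k+1$ in place of $k$. So in the completion $\widehat\cO$ we may assume $\xi(u)=\lambda u$. Then $\xi$ induces $u\partial_u$ on the graded ring of every monomial valuation in $s,u$ with positive weights.

Write $g\in K_j^\times$ as $p/q$, with $p,q$ coprime in $\widehat\cO$. From $\xi(g)=0$ we get $\xi(p)=cp$ and $\xi(q)=cq$ for some $c\in\widehat\cO$. So every vertex of the Newton polygons of $p$ and $q$ has $u$-degree equal to the residue of $c$. Each polygon thus has a single vertex, and $g$ is a power of $s$ times a unit. Hence $d\log g\in\cT^\vee$.

Now choose $g_k\in K_j$ as in (L2). The wedge product of the $d\log g_k$ has order $0$ along $E$, so it does not lie in $\fm\bigwedge\cT^\vee$. The $d\log g_k$ therefore span a direct summand of $\cT^\vee$. Its annihilator $\cF_j$ is then a direct summand of $\cT$, a contradiction.
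\end{proof}

{\sc Conclusion.} Work on a chart of $\cW$. It is klt for some boundary, so it is Cohen--Macaulay and has quotient singularities in codimension two. With $\cT=T(-\log D)$, consider the sequences of reflexive sheaves
\begin{gather*}
0\to\cF_{i-1}\to\cF_i\to\cO(F_{i-1}-F_i)\to0,\\
0\to\cF_r\to\cT\to f^*T_B(-\log\Delta)\to0 .
\end{gather*}
They are left exact, and exact in codimension one. On the smooth local covers at points of codimension two they are exact, by Lemma \ref{Lem:codim2}: a map of vector bundles which is an isomorphism in codimension one is an isomorphism. Taking invariants, we find that they are exact outside a closed set $S$ of codimension at least three.

If the left term of one of the sequences is locally free, its local cohomology sheaf $\mathcal H^2_S$ vanishes, so that sequence is exact everywhere. By induction, all $\cF_i$ and $\cT$ are locally free and all the sequences are exact. By {\bf C}, $\cW$ is toroidal. The last sequence shows that it is log smooth over $B$. So $\cW$ is flagged. The assertion on the components of $D$ is inherited from $X_0$. \qed

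\medskip
We record one more property of the construction. The divisors $\Lambda_i-M_i$ are effective and anti-nef over $W$. By the negativity lemma, the union of their supports is the preimage of a closed set $\Sigma\subset W$. For a toroidal valuation $E$, all $\beta_i(E)$ vanish, so all $\gamma_i(E)$ vanish by \eqref{Eq:gamma}. Hence
\begin{equation}\label{Eq:Sigma}
\Sigma\text{ contains no stratum of }W.
\end{equation}

\subsection{The neighborhood of a stratum}

\begin{lemma}\label{Lem:stratum}
Let $\cW$ be any flagged stack, and let $S$ be a locally closed stratum with cone $\sigma$.
\begin{enumerate}
\item The map $(f,\rho)$ is injective on $N_\sigma$, and the components of $D$ have no self-intersections.
\item On each component of a fiber of $S\to B$, each $\cO(-R_i)$ has a nonzero holomorphic section.
\item Suppose that $\cW$ is smooth. The stabilizer of a point of $S$ embeds in $\TT=N_\sigma\otimes\CC^\times$ through its action on the normal bundles of the components of $D$. Its image lies in the kernel of $(f,(\rho_i)_{i\in I})$ on $\TT$, for some set $I$ for which this kernel is finite.
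\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $\cW$ is smooth and $D$ is snc. Restrict to a polydisc around a point of $f(S)$, with coordinates $t_1,\dots,t_b$ adapted to $\Delta$. Put
$$\alpha_i=dx_{i+1}\wedge\dots\wedge dx_r\wedge dt_1\wedge\dots\wedge dt_b .$$
We have $\theta_i\lrcorner\,\alpha_0=\pm x_1\cdots x_i\,\alpha_i$. So $\alpha_i$ is locally a monomial times a nowhere vanishing logarithmic form, and $\dv\alpha_{i-1}-\dv\alpha_i=R_i$.

Let $z_1,\dots,z_k$ be local equations of the components of $D$ through $S$. Let $\cN$ be the open part of the deformation to the normal cone of $S$, with parameter $z$, on which the $z_j/z$ are units. It is smooth over the $z$-line, and its special fiber $\cN_0$ is a $\TT$-torsor over $S$. A basis of logarithmic forms on $\cW$ pulls back to a basis of forms relative to the $z$-line. All differentials below are relative ones. Thus $\alpha_i=z^{a_i}\tilde\alpha_i$ with $\tilde\alpha_i$ nowhere zero. Dividing each $t_j$ by the appropriate power of $z$ gives functions $y_{r+j}$ with $\tilde\alpha_r=dy_{r+1}\wedge\dots\wedge dy_{r+b}$.

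By descending induction we find holomorphic functions $y_i$ near $\cN_0$ with $\tilde\alpha_{i-1}=dy_i\wedge\tilde\alpha_i$. The product $y$ of $x_i$ with a power of $z$ is regular, and $dy\wedge\tilde\alpha_i=z^a\tilde\alpha_{i-1}$ with $a\geq0$. Suppose $a>0$. Near each point of $\cN_0$ there is then a unique germ $\varphi$ with $y=\varphi(y_{i+1},\dots,y_{r+b})$ on $\cN_0$. By uniqueness, the functions $\varphi(y_{i+1},\dots,y_{r+b})$ glue to a function $y'$ near $\cN_0$, and $dy'\wedge\tilde\alpha_i=0$. Replacing $y$ by $(y-y')/z$ lowers $a$ by one. After $a$ steps we obtain $y_i$.

The functions $z,y_1,\dots,y_{r+b}$ are invariant coordinates on every chart along $\cN_0$. Since $\cN$ is generically a scheme, $\cN_0$ is a manifold. The forms $\tilde\alpha_i|_{\cN_0}$ are homogeneous under $\TT$. So on $\cN_0$ we may replace $y_i$, for $i\leq r$, by its Fourier component of weight $\rho_i$, and keep the relation $\tilde\alpha_{i-1}=dy_i\wedge\tilde\alpha_i$. We obtain a $\TT$-equivariant local isomorphism
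$$y:\cN_0\to\CC^{r+b}.$$
The function $y_i$ is a section of $\cO(-R_i)$ on $S$, which proves (2).

The stabilizer of a point of $S$ is the stabilizer in $\TT$ of a point $p\in\cN_0$ above it. It lies in the stabilizer of $y(p)$, which has the same Lie algebra and is therefore finite. The coordinates $y_{r+j}$ coming from components of $\Delta$ are units. So the stabilizer of $y(p)$ is the kernel in (3), with $I=\{i\leq r:y_i(p)\neq0\}$. This proves (3) and the injectivity in (1).

In general, apply this to a toroidal resolution of a small chart, and to a cone of full dimension in $\sigma$. We get the injectivity in (1). Distinct local branches of $D$ thus have distinct values of $(f,\rho)$, so they belong to distinct components. Now (2) follows from a global toroidal resolution, in which the stratum of a cone of full dimension in $\sigma$ maps isomorphically to $S$.
\end{proof}

\subsection{Proof of Theorem \ref{Th:size}}\label{Sec:size}
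Fix a component $\Delta'$ of $\Delta$. Take a general complete intersection curve in $B$, a point $0$ where it meets $\Delta'$, and a small affine neighborhood $T$ of $0$ in the curve. By Bertini's theorem, $\cW_T$ is flagged over $(T,0)$, with coarse space $W_T$, and $K_{W_T}+D\sim F_r$. The properties of the $M_i$, property \eqref{Eq:Sigma}, and the hypotheses on the generic fiber persist over $T$.

A \emph{special stratum} is the closure $S$ of a stratum of $W_T$ lying over $0$. Its \emph{excess} is $\dim S-\dim\mu(S)$. Our aim is a bounded linear system which is generically finite on every special stratum.

{\sc Strata of small excess.} Let $S$ have excess at most $1$. Put $w=\dim\mu(S)\leq r$, and take general $H_1,\dots,H_w\in|H|$. The pair $(\cW_T,D+\sum H_k)$ is toroidal. A component $\Phi$ of $S\cap H_1\cap\dots\cap H_w$ is the coarse space of the closure $\cC$ of one of its strata. It is a point or a curve, it is contracted by $\mu$, and it is not contained in $\Sigma$.

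\begin{lemma}\label{Lem:curve}
The generic stabilizer of $\cC$ is trivial. If $\Phi$ is a curve, then $\Lambda_r\cdot\Phi\geq\kappa$, where $\kappa>0$ depends only on $r$.
\end{lemma}

\begin{proof}
By the residue and conormal sequences, $\Omega^1_{\cW_T}(\log D)|_\cC$ is an iterated extension of trivial bundles and, if $\Phi$ is a curve, of one copy of the logarithmic canonical bundle $\omega$ of $\cC$. Each $\cO(F_i)$ is a quotient of an exterior power of $\Omega^1_{\cW_T}(\log D)$. So the generic stabilizer acts trivially on all $\cO(F_i)$, and is trivial.

Let $\Phi$ be a curve with $\Lambda_r\cdot\Phi\leq1$. Since $\Phi\not\subset\Sigma$, we have $\Lambda_{r-1}\cdot\Phi\geq0$. Hence $\deg\omega=F_r\cdot\Phi\leq1$. So $\cC$ has at most six stacky points off its boundary; let $m_p$ be their orders.

The bundle $\cO(F_i)|_\cC$ receives a nonzero map from $\cO$ or from $\omega$, so its degree is at least $-2$. At each point its character is trivial or is that of $\omega$. Thus $F_i\cdot\Phi=a-\sum1/m_p$, where $a\geq-2$ is an integer and the sum has at most six terms. Such numbers satisfy the descending chain condition. So do the possible values of $\Lambda_r\cdot\Phi=\sum\tau^{r-i}F_i\cdot\Phi$, and these values are positive.
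\end{proof}

Choose an integer $c_r$ with $(c_r-1)\kappa>1$. Then choose $c_{r-1},\dots,c_1\in[0,1)$ in turn, so that $Q=\sum c_i\Lambda_i$ is an integral combination of the $F_j+hH$. Put
$$L=F_r+Q+(r+1)H .$$
This is a combination of $H$ and the $F_i$ with integer coefficients between $0$ and $C$. We produce sections by the method of isolated non-klt points, as in \cite{AS}.

\begin{lemma}\label{Lem:section}
If $S$ has excess at most $1$, then $L-H$ has a section on $W_T$ which is nonzero at the generic point of $S$ and vanishes on the union $D'$ of the components of $D$ not containing $S$.
\end{lemma}

\begin{proof}
Let $q$ be a general point of $\Phi$. The $F_i$ are Cartier at $q$, by Lemma \ref{Lem:curve}, and $q\notin\Sigma\cup D'$. Put $\fb=\fm_q\,I_{D'}$. If $\Phi$ is a point, put $\fa=\cO$ and $k=1$.

If $\Phi$ is a curve, choose an ample $\QQ$-divisor $A$ such that $(c_r-1)\Lambda_r-A$ is ample and $A\cdot\Phi>1$. Put $\fa=I_\Phi+\fm_q^{k+1}$. It is an extension of $\cO_\Phi(-(k+1)q)$ by $I_\Phi$, so $\fa\otimes\cO(kA)$ is globally generated for $k$ large and divisible. Near $q$ the pair $(W_T,D+\sum H_j)$ is the product of a toric pair with $\Phi$. Take a monomial valuation with weight $1$ on a coordinate of $\Phi$ and large weights on the toric factor. It has log discrepancy $1$, and value $k+1$ on $\fa$. So the pair together with $\fa^{1/k}$ is not log canonical at $q$.

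In both cases, for $0<\epsilon\ll\epsilon'\ll1$, the point $q$ is an isolated non-klt point of
\begin{equation}\label{Eq:triple}
\Big(W_T,\ D-\epsilon Z+(1-\epsilon)\sum H_j,\ \fa^{1/k}\,\fb^{\epsilon'}\Big).
\end{equation}
Take a log resolution $\nu:\widetilde W\to W_T$ of all the data, on which $\fa$ and $\fb$ define divisors $G_\fa$ and $G_\fb$. The divisor
$$\Xi=\sum c_iM_i+\epsilon Z+\epsilon\sum H_j+(r-w)H-\tfrac1kG_\fa-\epsilon'G_\fb$$
is nef and big over $T$. By Kawamata--Viehweg vanishing and the Leray spectral sequence, the sheaf $\cJ=\nu_*\cO(K_{\widetilde W}+\lceil\Xi\rceil)$ has $H^1(\cJ)=0$.

The divisor $K_{\widetilde W}+\lceil\Xi\rceil$ pushes forward to
$$K_{W_T}+D-D'+Q+\sum H_j+(r-w)H\ \sim\ L-H-D'.$$
So $\cJ\subset\cO(L-H-D')$. Near $q$ we have $\sum c_iM_i=\nu^*Q$, so this subsheaf is defined there by the multiplier ideal of \eqref{Eq:triple}. Thus $q$ is an isolated point of the support of the quotient. The vanishing gives a section of $L-H-D'$ which is nonzero at $q$.
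\end{proof}

\begin{proposition}\label{Prop:finite}
The rational map $\phi$ given by $H^0(W_T,L)$ is defined at the generic point of every special stratum $S$, and is generically finite on $S$. The stabilizer at that generic point is trivial.
\end{proposition}

\begin{proof}
If $S$ has positive excess, some boundary divisor of $S$ has the same image in $P$. Otherwise a general fiber of $S\to\mu(S)$ would be a complete variety of positive dimension inside the open stratum. On that fiber $H$ is trivial, and $-F_i\sim-R_1-\dots-R_i$ is effective by Lemma \ref{Lem:stratum}(2). This contradicts the ampleness of $\Lambda_r$.

So there is a chain of special strata $S_0\subset\dots\subset S_e=S$, all with the same image in $P$, in which $S_j$ has excess $j$. Multiply the section of Lemma \ref{Lem:section} for $S_0$ by sections of $H$. This shows that $\phi$ is defined at the generic point of $S_0$ and is generically finite on $S_0$. The stabilizer there is trivial by Lemma \ref{Lem:curve}.

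Let $\sigma_j$ be the cone of $S_j$. For $j\geq1$, some facet of $\sigma_0$ contains $\sigma_j$ but not $\sigma_{j-1}$. Its stratum $S'$ satisfies $S_0\subset S'\subset S_j$ and has excess $1$. A ray of $\sigma_{j-1}$ outside the facet gives a component of $D$ which contains $S_{j-1}$ but not $S'$; here we use Lemma \ref{Lem:stratum}(1). Lemma \ref{Lem:section} for $S'$ therefore gives a section of $L$ which vanishes on $S_{j-1}$ but not on $S_j$. So $\dim\phi(S_j)>\dim\phi(S_{j-1})$, and the proposition follows.
\end{proof}

{\sc Multiplicities.} Take a resolution $\widetilde W\to W_T$ with snc special fiber $\sum m_EE$, on which the $M_i$ are defined and $\phi$ is a morphism. Let $\widetilde L$ be the moving part of $L$. For a divisor $M$, write $\deg M$ for $M\cdot\widetilde L^{r-1}$ on the generic fiber.

The nef divisor $\widetilde L+M_i+H$ pushes forward on the generic fiber of $P_T$ to a divisor bounded by $CH$, up to linear equivalence. So its volume is at most $CV$, and
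$$\deg\widetilde L,\quad \deg M_i,\quad \deg H\quad\leq\quad CV.$$
We have $\deg\widetilde L=\sum m_E\,\widetilde L^r\cdot E$. All terms are nonnegative, and $\widetilde L^r\cdot E\geq1$ when $E$ comes from $W_T$, by Proposition \ref{Prop:finite}. This proves (1).

{\sc Slopes.} The following is a quantitative form of a familiar Lipschitz estimate for nef divisors; compare \cite{BFJ}. Let $M$ be one of the nef divisors $M_i$ or $\dv x_i$. Write $M=M^+-M^-+\sum a_EE$, where $M^\pm$ are the positive and negative horizontal parts. Then $\deg M^\pm\leq CV$.

By \eqref{Eq:Sigma}, the coefficients of $M$ along toroidal divisors are given by a function $M(\cdot)$ which is linear on each cone of $\cW$. The $\rho_i$ are combinations of these $2r$ functions with bounded coefficients. So it suffices to bound $M(v)$.

Fix $c\in\RR$, and let $\mathcal E$ be the set of $E$ with $a_E/m_E\leq c$. Since the special fiber is numerically trivial,
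\begin{multline*}
\sum_{E\in\mathcal E,\ E'\notin\mathcal E}(m_Ea_{E'}-m_{E'}a_E)\ E\cdot E'\cdot\widetilde L^{r-1}\\
=\sum_{E\in\mathcal E}m_E\,E\cdot(M-M^++M^-)\cdot\widetilde L^{r-1}\ \leq\ \deg M^+ .
\end{multline*}
All terms on the left are nonnegative. Hence $|m_Ea_{E'}-m_{E'}a_E|\leq CV$ whenever $E\cdot E'\cdot\widetilde L^{r-1}\geq 1$.

Let $\sigma$ be a two-dimensional cone with both rays over $\Delta'$, and let $S$ be a corresponding special stratum. At the generic point of $S$ we have a toric surface singularity, and $\widetilde W$ is obtained from its minimal resolution by blowing up closed points. So there are toroidal components $E,E'$, with primitive vectors $u,u'\in\sigma$, such that $E\cap E'$ has a component dominating $S$. Proposition \ref{Prop:finite} gives $E\cdot E'\cdot\widetilde L^{r-1}\geq1$. Then $v=m_Eu'-m_{E'}u$ satisfies (2).

Finally, a horizontal component $E$ of $D$ contains a special stratum of dimension $r-1$. So $\deg E\geq1$, by Proposition \ref{Prop:finite}. Its coefficient in $M$ is therefore at most $CV$ in absolute value. This proves (2) for horizontal rays. \qed

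\subsection{Proof of Theorem \ref{Th:untwist}}
Put $m=\dim\cY$. We shrink the stabilizers by a fixed factor at the cost of an alteration of bounded degree, and then repeat. We begin with a form of Kawamata's covering trick \cite{Ka}.

\begin{lemma}\label{Lem:cover}
Let $\cB$ be a smooth Deligne--Mumford stack of dimension $b$, generically a scheme, with projective coarse space and an snc divisor $\Delta$. Suppose that the stabilizers are killed by $e$ and act faithfully on a sum of $s$ line bundles. There is a finite flat cover $B'\to\cB$ by a smooth projective variety, of degree at most $e^{s(b+1)}$, on which $\Delta$ pulls back to a reduced snc divisor.
\end{lemma}

\begin{proof}
Twist each line bundle so that its $e$-th power comes from a very ample bundle on the coarse space. For each of them, adjoin $e$-th roots of $b+1$ general sections of that power. By Bertini's theorem, the zero divisors of these sections together with $\Delta$ have normal crossings. So the cover is smooth, and the pullback of $\Delta$ is snc. At each point of the cover each line bundle has a nonvanishing section, so the stabilizers are trivial. Take a connected component.
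\end{proof}

The next construction goes back to Fujiki \cite{Fu} and to the Waterman points of \cite{KKMS}.

\begin{lemma}\label{Lem:shrink}
Let $\cY\to B$ be a semistable orbifold family with stabilizers of order at most $M$, where $M\geq 2$. There is an orbifold family $\cY'\to B$ whose stabilizers have order at most $(1-\frac1{2m})M$, and on which $f^*\Delta$ has coefficients at most $m^{2^m}$. Its coarse space is a modification of $Y$, trivial over the locus where $\cY$ is a scheme.
\end{lemma}

\begin{proof}
The line bundles present $\cY$ as a quotient by a torus. Let $\cZ$ be an irreducible component of the stacky locus. Let $g$ be an element of the torus, of prime order $\ell$, in the generic stabilizer of $\cZ$. Then $\cZ$ is a connected component of the fixed locus of $g$. So it is smooth, and the eigenvalues $\exp(2\pi\sqrt{-1}\,\lambda_i)$ of $g$, with $0\leq\lambda_i<1$, are constant along it. For a given $i$, fewer than $\ell/2m$ powers of $g$ have $\lambda_i>1-\frac1{2m}$. Replacing $g$ by a nontrivial power, we may assume that $\lambda_i\leq1-\frac1{2m}$ for all $i$.

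Near a point of $\cZ$ with stabilizer $G$, there are eigencoordinates $z_i$ in which $f$ is monomial. Give $z_i$ the weight $\lambda_i$. The resulting filtration does not depend on the eigencoordinates, since a monomial with the same $g$-eigenvalue as $z_i$ has weight at least $\lambda_i$. So it defines a projective modification $Y'\to Y$. Locally $Y$ is toric, and $Y'$ is its star subdivision at the lattice point $(\lambda_i)$. The new maximal cones are simplicial, of index at most $\lambda_i|G|$.

Let $\cY'$ be the canonical smooth stack of $Y'$. Its stabilizers are dual to the local class groups. These groups are generated by the exceptional divisor and by the transforms of the given line bundles. The toric description now shows that $\cY'$ is an orbifold family. The coefficient of the exceptional divisor in $f^*\Delta$ is at most $m$ times the largest coefficient at the generic point of $\cZ$.

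Apply this construction in turn to the strict transforms of all components of the original stacky locus. No step increases a stabilizer, and every point over that locus is affected at least once. The components are locally coordinate subspaces, so at most $2^m$ of them pass through a point. This gives the bound on the coefficients.
\end{proof}

\begin{lemma}\label{Lem:restore}
Let $\cY\to B$ be an orbifold family on which $f^*\Delta$ has coefficients at most $a$. There are an alteration $B'\to B$, of degree bounded in terms of $m$ and $a$, and a semistable orbifold family $\cY'\to B'$ with a representable projective morphism to $\cY\times_BB'$ which is an isomorphism on generic fibers.
\end{lemma}

\begin{proof}
We use \cite{ALT}, Theorem 2.7. To a map $\Sigma_1\to\Sigma_2$ of cone complexes it assigns a projective alteration $\Sigma_2'$ of $\Sigma_2$, that is, a projective subdivision with sublattices of finite index, and a projective subdivision $\Sigma_1'$ of $\Sigma_1\times_{\Sigma_2}\Sigma_2'$. Both new complexes are regular, and each cone of $\Sigma'_1$ maps onto a cone of $\Sigma'_2$, surjectively on lattices. The assignment commutes with surjective maps of complexes which are isomorphisms on each cone and its lattice.

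Let $\Sigma_2$ be the barycentric subdivision of the complex of $(B,\Delta)$. Let $\Sigma_1$ be the pullback of the complex of $(\cY,f^{-1}\Delta)$. The maps from a cone of $\Sigma_1$ to a cone of $\Sigma_2$ belong to a finite list, depending on $m$ and $a$. Form the disjoint union of the cones of $\Sigma_2$, and over each of them the disjoint union of the cones mapping to it. This map of complexes covers $\Sigma_1\to\Sigma_2$. By identifying isomorphic pieces, it also covers one of finitely many maps. So the alteration induced on each cone of $\Sigma_2$ belongs to a finite list.

The complex $\Sigma_2'$ defines a smooth toroidal stack $\cB$, birational to $B$, with stabilizers of bounded order. Being barycentric, $\Sigma_2$ has a map to $\RR_{\geq0}^b$ which identifies each cone with a face. The rays of $\Sigma_2'$ have boundedly many images under it. Add up the boundary divisors of $\cB$ whose rays have the same image. This gives boundedly many line bundles, and the stabilizers act faithfully on their sum.

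Take $B'\to\cB$ from Lemma \ref{Lem:cover}. Let $\cY'$ be the modification of the saturated pullback of $\cY$ defined by $\Sigma_1'$. It is a semistable orbifold family. Its generic fiber is unchanged, because $\Sigma_1$ has no horizontal rays.
\end{proof}

A representable morphism does not increase stabilizers. So after $O(\log M)$ applications of Lemmas \ref{Lem:shrink} and \ref{Lem:restore}, all stabilizers are trivial. Each application uses an alteration of degree at most $C$. This proves the theorem. \qed

\subsection{Proof of Theorem \ref{Th:main}}
We first find a datum which satisfies the hypotheses of Theorem \ref{Th:size}, with $r\leq C$ and $V\leq d^C$. In its flagged model we find a closed substack $\cX\subset\cW$ with the following properties.
\begin{itemize}
\item[(a)] With the induced logarithmic structure, $\cX$ is log smooth over the modified base. It has a birational morphism to $X$.
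\item[(b)] For each component $\Delta'$ of $\Delta$, the coefficients in $f^*\Delta'$ of the components meeting $\cX$ add up to at most $Cd^{\,n+1}$.
\end{itemize}
If a point $0$ of a curve $B$ is given, we include it in $\Delta$. Let $A$ be the given very ample line bundle on $X$.

{\sc Singular generic fiber.} Let $P$ be the normalization of $X$, and let $r=n$. General sections $s_0,\dots,s_{n+1}$ of $A$ map $X_\eta$ finitely and birationally onto a hypersurface $\Psi=0$ of degree $d$. Write $\Psi_j=\partial\Psi/\partial s_j$ and $x_i=s_i/s_0$. Extend $\dv(s_0\cdots s_n\Psi_{n+1})$ from $P_\eta$ to an effective Cartier divisor $Z$ on $P$. After adding to $Z$ the preimage of a suitable divisor of $B$, the map $x$ is \'etale off $Z$.

The twisted vector field
$$\Psi_{n+1}\partial_j=s_j\big(\Psi_{n+1}\,\partial/\partial s_j-\Psi_j\,\partial/\partial s_{n+1}\big)$$
is regular on the hypersurface. By Seidenberg's theorem it is regular on the normalization $P_\eta$. Hence $F_i\leq2nZ$ on $P_\eta$, and we may take $H=2n(n+d)A$. Then $V\leq Cd^{\,n+1}$, and $\cX=\cW$ satisfies (a) and (b).

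{\sc Smooth generic fiber.} Here we modify an ambient space, and obtain transversality from a group action, in the spirit of \cite{Te}. Let $r=2n+b$ and $c=r-n$. General sections of $A$ give a finite morphism $X\to\PP^r\times B$, which embeds $X_\eta$ transversally to all torus orbits. Let $x_i$ be the torus coordinates.

By \cite{Mu}, Theorem 1, the scheme $X_\eta$ is cut out by forms $g_a$ of degree $d$. We take their coefficients to be sections of a line bundle on $B$. Consider the matrix with rows
$$(g_a,\ \partial_1g_a,\ \dots,\ \partial_rg_a).$$
Let $J$ be the ideal generated by the $g_a$ and all $c\times c$ minors. Let $J'$ be generated by those minors which involve the first column. By transversality, $J$ is trivial over $\eta$. So there is an effective Cartier divisor $\Theta$ on $B$ whose local equation $\vartheta$ lies in $J$. Put $I=J'+\vartheta J$.

Let $P$ be the normalized blowup of $IJ$, and let $Z$ be the pullback of the toric boundary plus $\Theta$. Let $H$ be $\cO(2cd+1)\otimes IJ\cO_P$, twisted by an ample bundle from $B$. Then $P_\eta=\PP^r_\eta$, all $F_i$ are zero on it, and $V=(2cd+1)^r$. So $\cW_\eta=\PP^r_\eta$. Let $\cX$ be the closure of $X_\eta$ in $\cW$.

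Let $\cG\to B$ be the smooth group scheme, with connected fibers, of the substitutions $x_j\mapsto(1+\vartheta u_j)x_j$. Such a substitution sends a form $g$ to $g+\vartheta\sum u_j\partial_jg$ modulo $\vartheta^2$. We have $\vartheta\in J$ and $\partial_jJ'\subset J$, so $\cG$ preserves $J$ and $I$. It therefore acts on $P$, also after modifying the base, and it preserves $Z$ and the $\theta_i$. Apply the uniqueness argument of Section \ref{Sec:model} over the base $\cG$. It shows that the action lifts to $\cW$. In particular, the $\vartheta\partial_j$ are regular logarithmic vector fields on $\cW$ over $B$.

Consider a point of the closure of $X_\eta$ in $P$. The invertible ideals $J\cO_P$ and $I\cO_P$ are trivial over $\eta$, so neither is generated at this point by an element vanishing on $X_\eta$. Hence they are generated by $\det\mathsf A$ and $\vartheta\det\mathsf A$, where, after renumbering, $\mathsf A=(\partial_jg_a)_{a,j\leq c}$. By Cramer's rule, the vector
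$$\psi=\vartheta^{-1}\mathsf A^{-1}(g_1,\dots,g_c)^{\mathsf T}$$
is regular. So is the matrix $\vartheta\mathsf A^{-1}$. For $j\leq c$, with $\be_j$ the standard basis vector,
$$\vartheta\partial_j\psi=\be_j-\vartheta\mathsf A^{-1}(\partial_j\mathsf A)\,\psi .$$
So $\{\psi=0\}\subset\cW$ is log smooth over $B$, of relative dimension $n$, and the fields $\vartheta\partial_j$ span its normal bundle. It is normal, so $\cX$ is locally a union of its connected components. The map from $\cX$ to the image of $X$ lifts to $X$, by normality. This proves (a).

For (b), restrict to a curve $T$ as in Section \ref{Sec:size}. A component $E'$ of the special fiber of $\cX_T$ lies in a unique component $E$ of the special fiber of $\cW_T$, and has the same multiplicity. Since the $\vartheta\partial_j$ span the normal bundle, the orbit of $E'$ under $\cG$ is dense in $E$.

The sheaf $\cO(L)$ is $\cG$-equivariant. So the open subset of $E$ on which the stabilizers are trivial, $\phi$ is defined, and $\phi|_E$ is quasi-finite is invariant. It is nonempty by Proposition \ref{Prop:finite}, and therefore it meets $E'$. Thus $\phi$ is generically finite on every $E'$. As in Section \ref{Sec:size}, the sum of the multiplicities is at most the volume of $L$ on $X_\eta$. This volume is at most $(Cd)^nd$, which proves (b).

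{\sc The main base change.} Let $e$ be the least common multiple of all integers up to the bound in (b). By Chebyshev's estimate, $e\leq\exp(Cd^{\,n+1})$. Take the stack of $e$-th roots of the $b$ smooth divisors making up $\Delta$. Lemma \ref{Lem:cover} gives a cover $B'\to B$ of degree at most $\exp(Cd^{\,n+1})$.

If $b=1$ and $0$ is given, we use at $0$ only the least common multiple of the coefficients in (b) over $0$. By Landau's estimate, positive integers with sum at most $k$ have least common multiple at most $\exp(C\sqrt{k\log k})$. So the ramification over $0$ is at most $\exp\big(C\sqrt{d^{\,n+1}\log d}\,\big)$.

Replace $\cW$ by the open union of the strata meeting $\cX$. Then replace both stacks by their saturated pullbacks to $B'$. Now the generator of each ray maps to $0$ or to a generator $\be_j$ of a ray of the base. The lattices $N_\sigma\cap\ker f$ have not changed. So by Theorem \ref{Th:size}(2), the generators of the horizontal rays satisfy $|\rho|\leq d^C$. Likewise, each edge of each polyhedron
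$$\sigma_j=\sigma\cap f^{-1}(\be_j)$$
is parallel to a nonzero lattice vector with $|\rho|\leq d^C$.

{\sc Small simplices.} The lengths of the edges are not bounded, so we take a Delaunay subdivision. On each cone $\sigma$, consider the largest convex homogeneous function which is $\leq0$ on $\sigma\cap\ker f$ and is $\leq|\rho(a)|^2$ at each lattice point $a$ of each $\sigma_j$.

Only finitely many $a$ matter. Indeed, the lattice points of $\sigma_j$ lie in finitely many translates of $\sigma\cap\ker f$ by such points, and $|\rho|^2$ is proper on $\sigma_j$ by Lemma \ref{Lem:stratum}(1). The functions agree on common faces, so they define a projective subdivision. Refine it to a projective simplicial subdivision without further rays. Each ray is now an old horizontal ray, or is generated by a lattice point of some $\sigma_j$.

\begin{lemma}\label{Lem:small}
If $a,a'\in\sigma_j$ generate rays of one cone of the subdivision, then $|\rho(a'-a)|\leq d^C$.
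\end{lemma}

\begin{proof}
We use the proximity argument of integer programming \cite{CGST}. There is a linear function $l$ such that both $a$ and $a'$ minimize $|\rho|^2-l$ on the lattice points of $\sigma_j$.

Embed the direction space of $\sigma_j$ in $\RR^r$ by $\rho$. Its lattice lies in $\ZZ^r$. This space, and the direction spaces of the facets of $\sigma_j$, are spanned by lattice vectors of length at most $d^C$. Cut the space into chambers by the facet directions and the coordinate hyperplanes. By Cramer's rule, each extremal ray of a chamber contains a nonzero lattice vector of length at most $d^C$. Write $a'-a=\sum c_kv_k$ with $c_k\geq 0$, using at most $r$ such vectors from one chamber.

Suppose that $c_1>1$. Put $v=v_1$ and $v'=a'-a-v$. Both lie in the chamber. So the value of each facet functional at $a+v$ and at $a+v'$ lies between its values at $a$ and $a'$, and both points lie in $\sigma_j$. Since the chamber lies in an orthant, $\langle v,v'\rangle>0$. The sum of the values of $|\rho|^2-l$ at $a+v$ and $a+v'$ is less by $2\langle v,v'\rangle$ than the sum at $a$ and $a'$. This contradicts minimality. So all $c_k\leq1$.
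\end{proof}

{\sc Conclusion.} Perform the subdivision, and pass to the smooth toroidal stack whose lattices are spanned by the generators of the rays. This stack is flagged. In each of its lattices, $f$ maps onto the lattice of a cone of the base. The kernel of $f$ has a basis consisting of horizontal generators and of differences $a'-a$ as in Lemma \ref{Lem:small}. By Lemma \ref{Lem:stratum}(3), the order of a stabilizer is at most the absolute value of a nonzero minor of the matrix of $\rho$ in this basis. So it is at most $d^C$. By the same lemma, the stabilizers act faithfully on a sum of line bundles.

Let $\cY$ be the preimage of $\cX$ in this stack, and forget the horizontal boundary (\cite{AK}, Proposition 3.1). The divisor $f^*\Delta$ on $\cY$ is reduced. In particular, the stabilizers along vertical divisors are trivial. They are trivial along horizontal divisors too, since no horizontal ray was added. So $\cY\to B'$ is a semistable orbifold family. If $X_\eta$ is smooth, the horizontal cones are those of $\PP^r$, and the generic fiber has not been modified.

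Theorem \ref{Th:untwist} now completes the construction with a further alteration of degree at most $d^C$. This factor affects neither bound. \qed

\subsection{Proof of Theorem \ref{Th:lower}}
It suffices to treat $B=\PP^1$. For larger $b$, multiply the family by $\PP^{b-1}$, and restrict any alteration to a general line $\PP^1\times\{\mathrm{pt}\}$.

{\sc An obstruction.} We use the weight of a form, as in \cite{MN}. Let $t$ be a parameter at a point of the base, and let $\omega\neq0$ be a regular $n$-form on the smooth variety $X_\eta$. Let $w(\omega)$ be the least number $w$ such that $\ord_E(t^w\omega\wedge dt/t)\geq0$ for all divisorial valuations $E$ over $t=0$. A base change of ramification index $e$ multiplies $w(\omega)$ by $e$.

If there is a locally stable model $(Y,D)$, then $w(\omega)$ is an integer. Indeed, the fiber $Y_0$ is reduced, and after normalizing, $(Y,D+Y_0)$ is log canonical (\cite{Ko}, Section 2.1). The form $\omega$ has no horizontal poles. So it is enough to test the components of $Y_0$.

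{\sc Computing weights.} Let $\Pi=\{u\in\RR^{n+1}_{\geq0}:\sum u_i\leq d\}$. Let $h$ be a function from the lattice points of $\Pi$ to $\ZZ_{\geq0}$, with lower convex envelope $\varphi$. Consider the hypersurface in $\PP^{n+1}$ defined by
$$\Psi=\sum_uc_u\,p_u(t)\,x^u ,$$
where the polynomial $p_u$ has order $h(u)$ at $t=0$ and the $c_u\in\CC$ are general. Its generic fiber is smooth. An interior lattice point $u$ gives a regular form $\omega_u$, the residue of $x^u\,d\log x_0\wedge\dots\wedge d\log x_n/\Psi$. We claim that
$$w(\omega_u)=\varphi(u).$$

Consider the toric variety of the polyhedron above the graph of $\varphi$. Near $t=0$, the section $\Psi$ of $\cO(1)$ is general in a base point free system. So its zero locus is toroidal, with log canonical bundle $\cO(1)$. The form $t^w\omega_u\wedge dt/t$ corresponds to the section $t^wx^u$. For $w=\varphi(u)$, a power of this section is regular. It is nonzero on the orbit of a lower facet containing $(u,\varphi(u))$, and the zero locus of $\Psi$ meets that orbit. This proves the claim.

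{\sc Prescribing denominators.} There is $c_0=c_0(n)>0$ with the following property. Given positive integers $\ell_1,\dots,\ell_k\leq y$ with $ky\leq c_0d^{\,n+1}$, one can choose $h$ so that, for each $i$, $\varphi$ takes a value in $1/\ell_i+\ZZ$ at an interior lattice point.

To see this, put $a=\lfloor y^{1/(n+1)}\rfloor+1$ and
$$\lambda_i(u)=(u_0+au_1+\dots+a^nu_n)/\ell_i .$$
The function $\lambda_i$ vanishes on the $n$ vectors $a\be_j-\be_{j+1}$. It equals $1$ on the vector of digits of $\ell_i$ in base $a$. These $n+1$ vectors span a parallelepiped $\Pi_i$ of diameter at most $Ca$. The function $\lambda_i$ is integral at its vertices, and is congruent to $1/\ell_i$ modulo $\ZZ$ at one of its lattice points.

If $c_0$ is small, we can choose lattice points $q_1,\dots,q_k$ such that $q_i+\Pi_i$ lies in the interior of $\Pi$, and each of its points is strictly closer to $q_i$ than to the other $q_j$. For a large integer $K$, the convex function
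$$\varphi_0(u)=\max_i\Big(K\big(2\langle q_i,u\rangle-|q_i|^2\big)+\lambda_i(u-q_i)\Big)$$
equals its $i$-th term on $q_i+\Pi_i$. Let $h=\lceil\varphi_0\rceil$. Then $\varphi\geq\varphi_0$, with equality at the vertices of $q_i+\Pi_i$, and hence on all of $q_i+\Pi_i$. Adding an integer constant makes $h$ nonnegative.

{\sc Conclusion.} We can prescribe the orders of the $p_u$ at any finite set of points of the affine line. For each prime $\ell\leq c_0d^{\,n+1}$, use one point, with $k=1$ and $\ell_1=\ell$. All ramification indices over that point are then divisible by $\ell$, and so is the degree of the alteration. By Chebyshev's estimate, the product of these primes is at least $\exp(c\,d^{\,n+1})$.

At one more point, use all primes up to $y=c_1\sqrt{d^{\,n+1}\log d}$. There are $k\leq Cy/\log y$ of them, so $ky\leq c_0d^{\,n+1}$ if $c_1$ is small. All ramification indices over this point are divisible by their product, which is at least $\exp\big(c\sqrt{d^{\,n+1}\log d}\,\big)$. \qed

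\begin{thebibliography}{MMMMM}

\bibitem[Ab]{Ab} D. Abramovich, {\em Canonical models and stable reduction for plurifibered varieties}, arXiv:math/0207004.

\bibitem[AH]{AH} D. Abramovich and B. Hassett, {\em Stable varieties with a twist}, in Classification of algebraic varieties, Eur. Math. Soc., 2011, 1--38.

\bibitem[AK]{AK} D. Abramovich and K. Karu, {\em Weak semistable reduction in characteristic 0}, Invent. Math. 139 (2000), 241--273.

\bibitem[ATW]{ATW} D. Abramovich, M. Temkin and J. W\l odarczyk, {\em Relative desingularization and principalization of ideals}, arXiv:2003.03659.

\bibitem[ALT]{ALT} K. Adiprasito, G. Liu and M. Temkin, {\em Semistable reduction in characteristic 0}, arXiv:1810.03131.

\bibitem[ACSS]{ACSS} F. Ambro, P. Cascini, V. Shokurov and C. Spicer, {\em Positivity of the moduli part}, arXiv:2111.00423.

\bibitem[AS]{AS} U. Angehrn and Y.-T. Siu, {\em Effective freeness and point separation for adjoint bundles}, Invent. Math. 122 (1995), 291--308.

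\bibitem[Be]{Be} H. Bergner, {\em On the Lipman--Zariski conjecture for logarithmic vector fields on log canonical pairs}, Ann. Inst. Fourier 71 (2021), 407--446; arXiv:1712.04052.

\bibitem[BGMW]{BGMW} E. Bierstone, D. Grigoriev, P. Milman and J. W\l odarczyk, {\em Effective Hironaka resolution and its complexity}, Asian J. Math. 15 (2011), 193--228.

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, {\em Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010), 405--468.

\bibitem[BFJ]{BFJ} S. Boucksom, C. Favre and M. Jonsson, {\em Singular semipositive metrics in non-Archimedean geometry}, J. Algebraic Geom. 25 (2016), 77--139.

\bibitem[CHL+]{CHL} P. Cascini, J. Han, J. Liu, F. Meng, C. Spicer, R. Svaldi and L. Xie, {\em Minimal model program for algebraically integrable adjoint foliated structures}, arXiv:2408.14258.

\bibitem[CHLX]{CHLX} G. Chen, J. Han, J. Liu and L. Xie, {\em Minimal model program for algebraically integrable foliations and generalized pairs}, arXiv:2309.15823.

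\bibitem[CGST]{CGST} W. Cook, A. Gerards, A. Schrijver and \'E. Tardos, {\em Sensitivity theorems in integer linear programming}, Math. Programming 34 (1986), 251--264.

\bibitem[DM]{DM} P. Deligne and D. Mumford, {\em The irreducibility of the space of curves of given genus}, Publ. Math. IH\'ES 36 (1969), 75--109.

\bibitem[Fu]{Fu} A. Fujiki, {\em On resolutions of cyclic quotient singularities}, Publ. Res. Inst. Math. Sci. 10 (1974), 293--328.

\bibitem[HPPS]{HPPS} C. Haase, A. Paffenholz, L. Piechnik and F. Santos, {\em Existence of unimodular triangulations --- positive results}, Mem. Amer. Math. Soc. 270 (2021); arXiv:1405.1687.

\bibitem[HMX]{HMX} C. Hacon, J. McKernan and C. Xu, {\em ACC for log canonical thresholds}, Ann. of Math. 180 (2014), 523--571.

\bibitem[J]{dJ} A. J. de Jong, {\em Families of curves and alterations}, Ann. Inst. Fourier 47 (1997), 599--621.

\bibitem[Ka]{Ka} Y. Kawamata, {\em Characterization of abelian varieties}, Compositio Math. 43 (1981), 253--276.

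\bibitem[KKMS]{KKMS} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, {\em Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[Ko]{Ko} J. Koll\'ar, {\em Families of varieties of general type}, Cambridge Univ. Press, 2023.

\bibitem[KM]{KM} J. Koll\'ar and S. Mori, {\em Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[Mu]{Mu} D. Mumford, {\em Varieties defined by quadratic equations}, in Questions on algebraic varieties (C.I.M.E., Varenna, 1969), Cremonese, 1970, 29--100.

\bibitem[MN]{MN} M. Musta\c t\u a and J. Nicaise, {\em Weight functions on non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton}, Algebr. Geom. 2 (2015), 365--404.

\bibitem[SS]{SS} C. Spicer and R. Svaldi, {\em Effective generation for foliated surfaces: results and applications}, J. Reine Angew. Math. 795 (2023), 45--84.

\bibitem[Te]{Te} J. Tevelev, {\em Compactifications of subvarieties of tori}, Amer. J. Math. 129 (2007), 1087--1104.

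\bibitem[Xi]{Xi} G. Xiao, {\em On the stable reduction of pencils of curves}, Math. Z. 203 (1990), 379--389.

\end{thebibliography}
\end{document}
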